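\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{ithm}{Theorem}
\newtheorem{icor}[ithm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\bb}{\mathbb}
\newcommand{\cl}{\mathcal}
\newcommand{\ms}{\mathsf}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\bF}{\breve F}
\newcommand{\CT}{\operatorname{CT}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\cInd}{\operatorname{cInd}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Sht}{\operatorname{Sht}}
\newcommand{\spe}{\operatorname{sp}}

\title{Reduction to depth zero for local shtuka spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

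\begin{document}

\begin{abstract}
We compute the cohomology of basic local shtuka spaces at representations obtained by Yu's construction from an unramified twisted Levi subgroup $M\subset G$. In each degree, the multiplicity spaces for $G$ agree with those for $M$, together with the action of the Weil group of an unramified extension. There is no restriction on $p$ or on the cocharacter, and singular representations and torsion coefficients are allowed. For unramified Yu data, this reduces the computation to depth zero. For the proof, we express the cohomology through sheaves on the Witt vector loop group and compare constant terms on the special and generic fibers.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

\subsection{Main results}
Throughout, $G$ is a connected reductive group over a finite extension $F$ of $\bb Q_p$. To a basic element $b\in G(\bF)$ and a representation $V$ of $\widehat G$, Fargues and Scholze \cite{FS} attach a Hecke operator $i_b^*T_Vi_{1!}$. It sends a smooth representation $\pi$ of $G(F)$ to a complex of $G_b(F)$-representations with a Weil action. It is computed by the cohomology of local shtuka spaces, which are local Shimura varieties when $V$ is minuscule. Our aim is to determine
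\[
 H^i_G(b,V)[\pi]=H^i(i_b^*T_Vi_{1!}\pi)
\]
when $\pi$ comes from Yu's construction \cite{Yu}.

For general groups, three kinds of results are available. Hansen--Kaletha--Weinstein \cite{HKW} compute the Euler characteristic on elliptic elements, without the Weil action. Cotner--Feng \cite{CF} compute the Fargues--Scholze parameter of $\pi$ on inertia, and in many nonsingular cases on the whole Weil group, when $G$ is tame and $p$ does not divide the order of the Weyl group. Neither result determines the individual cohomology groups. The third method is that of special affinoids, developed for Lubin--Tate spaces (see \cite{Yos}, \cite{BW}, \cite{On}). Takaya \cite{Ta} extended it to general local Shimura varieties. For certain twisted Levi subgroups $M$ attached to unramified CM points, he found one explicit subrepresentation of $H^0_G(b,V)[\pi]$.

Yu's construction reduces the representation theory of $G(F)$ to depth zero (see \cite{AFMO}, \cite{DF}). We show that the same holds for the cohomology when the twisted Levi subgroups are unramified.

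Suppose that $G$ splits over $\bF$, and let $M\subsetneq G$ be an $F$-subgroup that becomes a Levi subgroup over $\bF$. Fix a generic element $X$ of depth $n\ge1$ (Definition \ref{def:generic}) and a point $x$ in the building of $M$. A smooth representation $\rho$ of $M(F)_x$ or $M(F)_{x,0}$ is \emph{of type $X$} if it has finite rank and $M(F)_{x,n}$ acts by the character defined by $X$. Yu's construction turns it into a representation
\[
 R(\rho)=\kappa\otimes\rho\quad\text{of}\quad K_x=M(F)_xG(F)_{x,n/2}\quad\text{or}\quad K_x^0=M(F)_{x,0}G(F)_{x,n/2},
\]
where $\kappa$ is the twisted Heisenberg--Weil representation. If $b\in M(\bF)$ is basic in $G$, the same construction applies to $M_b\subset G_b$ and a point $y$ in the building of $M_b$. We restrict $V$ to $\widehat M$ without changing notation.

\begin{ithm}[Section \ref{ss:char0}]\label{thm:A}
Use $\overline{\bb Q}_\ell$-coefficients. Suppose that $M$ is elliptic, $\rho$ is of type $X$, and $\tau=\cInd_{M(F)_x}^{M(F)}\rho$ is irreducible. Then $\pi=\cInd_{K_x}^{G(F)}R(\rho)$ is irreducible and supercuspidal, and the following hold for all $V$ and $i$.
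\begin{enumerate}
\item For every basic $b\in M(\bF)$, every $y$, and every representation $\rho_b$ of $M_b(F)_y$ of type $X$, there is a $W_E$-equivariant isomorphism
\[
 \Hom_{K_y}\bigl(R(\rho_b),H^i_G(b,V)[\pi]\bigr)\cong\Hom_{M_b(F)_y}\bigl(\rho_b,H^i_M(b,V)[\tau]\bigr).
\]
Here $E/F$ is a finite unramified extension independent of $V$, $i$, $\rho$ and $\rho_b$.
\item For every basic $b_0\in G(\bF)$, each irreducible subquotient of $H^i_G(b_0,V)[\pi]$ contains some nonzero $R(\rho_b)$, with $b\in M(\bF)$ $\sigma$-conjugate to $b_0$.
\end{enumerate}
\end{ithm}

If $\tau_b=\cInd\rho_b$ is irreducible and $\pi_b=\cInd R(\rho_b)$, then (1) reads
\begin{equation}\label{eq:sc}
 \Hom_{G_b(F)}\bigl(\pi_b,H^i_G(b,V)[\pi]\bigr)\cong\Hom_{M_b(F)}\bigl(\tau_b,H^i_M(b,V)[\tau]\bigr).
\end{equation}
The subrepresentation in \cite[Theorem 1]{Ta} corresponds to a single one-dimensional summand of $V|_{\widehat M}$. Theorem \ref{thm:A} accounts for all summands and all degrees. The representation $\tau$ may be singular or wild. The isomorphisms respect monodromy, which the Fargues--Scholze parameter does not record.

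Theorem \ref{thm:A} (1) comes from an integral statement that requires neither ellipticity nor cuspidality.

\begin{ithm}[Theorem \ref{thm:main}]\label{thm:B}
Use $\ell$-power torsion coefficients. Let $b\in M(\bF)$ be basic in $G$, and let $\rho$ and $\rho_b$ be representations of $M(F)_{x,0}$ and $M_b(F)_{y,0}$ of type $X$. Then
\[
 R\Hom_{K_y^0}\bigl(R(\rho_b),\,i_b^*T_Vi_{1!}\cInd_{K_x^0}^{G(F)}R(\rho)\bigr)\cong
 R\Hom_{M_b(F)_{y,0}}\bigl(\rho_b,\,i_b^*T_Vi_{1!}\cInd_{M(F)_{x,0}}^{M(F)}\rho\bigr).
\]
\end{ithm}

\begin{icor}[Section \ref{ss:char0}]\label{cor:C}
Let $G^0\subset\dots\subset G^r=G$ and $\phi_0,\dots,\phi_r$ be the groups and generic characters of a Yu datum. Suppose that each $G^j$ splits over $\bF$ and that $\phi_j$ factors through $(G^j/G^j_{\rm der})(F)$. Put $\phi=\prod\phi_j$. Let $b\in G^0(\bF)$ be basic, and let $\pi$ and $\pi_b$ be obtained from irreducible depth-zero supercuspidal representations $\tau$ of $G^0(F)$ and $\tau_b$ of $G^0_b(F)$. Then
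\[
 \Hom_{G_b(F)}\bigl(\pi_b,H^i_G(b,V)[\pi]\bigr)\cong\Hom_{G^0_b(F)}\bigl(\tau_b\otimes\phi,H^i_{G^0}(b,V)[\tau\otimes\phi]\bigr)
\]
as $W_E$-representations, for some finite unramified $E/F$.
\end{icor}

For work on the depth-zero side, see \cite{Fu} and \cite{GHILZ}. We do not treat ramified twisted Levi subgroups, non-basic $b$, or descent from $W_E$ to the reflex field. We compare multiplicity spaces, and make no claim about the Hecke algebra isomorphisms of \cite{AFMO}.

\subsection{Constant terms on the two fibers}
A local shtuka is locally given by a matrix $g$ over $A_{\rm inf}[1/\xi]$. Its level structure depends on $g$ modulo a power of the uniformizer. Its quasi-isogenies to $b$ depend only on its reduction $\bar g$ in the loop group $LG$. The left side of Theorem \ref{thm:B} is therefore a pairing of a sheaf in $g$, built from $\rho$, with an orbital sheaf in $\bar g$, built from $\rho_b$.

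Choose a parabolic subgroup of $G_{\bF}$ with Levi factor $M$. Frobenius need not preserve it, but the constant term of a sheaf with generic equivariance is independent of this choice. This lets us compute the constant term of the orbital sheaf (Theorem \ref{thm:orb}). On the generic fiber we let a central $\bb G_m\subset M_{\bF}$ act on $g$ by ordinary conjugation. This action does not descend to shtukas, but it localizes the pairing to $M$ (Theorem \ref{thm:hyp}).

The method draws on earlier ideas. Section \ref{s:gen} adapts Yu's intertwining argument and uses the Heisenberg Deligne--Lusztig varieties of \cite{TaY}. Section \ref{s:ct} is a sheaf-theoretic form of the theory of covers \cite{BK}; related geometric results are in \cite{KS} and \cite{BC}. Section \ref{s:hyp} is an analogue for tubes of the commutation of hyperbolic localization with nearby cycles (\cite{Ri}, \cite{AGLR}). That principle is also the basis of the depth-zero approach in \cite{Fu}.

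\subsection*{The structure of the paper}
Section \ref{s:gen} treats generic characters and attaches a sheaf to $R(\rho)$. Section \ref{s:ct} studies constant terms on $LG$. Section \ref{s:sht} writes the cohomology as a pairing, and Section \ref{s:hyp} localizes it to $M$. Section \ref{s:main} deduces the main results.

\subsection*{Notation}
Let $\varpi$ be a uniformizer of $F$, let $k=\bb F_q$ be the residue field, and write $W=W_{O_F}$. Frobenius is denoted by $\sigma$. Fix $\ell\ne p$ and the ring of integers $\cl O$ of a sufficiently large finite extension of $\bb Q_\ell$. Fix $\sqrt q\in\cl O$ and a nontrivial character $\psi\colon k\to\cl O^\times$. Until Section \ref{ss:char0}, the coefficient ring $\Lambda$ is a finite quotient of $\cl O$, and $\rho,\rho_b,\theta,V$ are finite free over $\Lambda$. For $a\in\frac12\bb Z$, put $\LL^a=\Lambda[-2a](-a)$.

Schemes over $\bar k$ are perfect. We often identify an $\bF$-group $H$ with its loop group $LH$. For a connected group $H$ over $k$ and a representation $\theta$ of $H(k)$, let $\cl L_\theta$ be the local system on $H$ attached to the Lang torsor $h\mapsto h^{-1}\sigma(h)$. It is equivariant for $\sigma$-conjugation $\gamma\mapsto h\gamma\sigma(h)^{-1}$. Since $\cl L_\psi$ has no cohomology on $\bb A^1$ or on the closed unit disc, we have the following principle.
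\begin{itemize}
\item[(V)] A constant complex $D$ on either space with $D\otimes\cl L_\psi\cong D$ is zero.
\end{itemize}

\section{Generic characters}\label{s:gen}
In this section, we determine the intertwining of generic characters over $\bF$ and realize $R(\rho)$ by a sheaf.

\subsection{Setup}
All parabolic subgroups $P=MU$ of $G_{\bF}$ have Levi factor $M$, and $\bar P=M\bar U$ is the opposite one. We fix one such $P$. Let $\lambda$ be the sum of the coroots in $U$, a central cocharacter of $M_{\bF}$.

Let $\cl B$ be the reduced building of $G_{\bF}$, and let $\cl B_M$ be the union of the apartments of the split maximal tori of $M_{\bF}$. We regard the Moy--Prasad groups $G_{z,r}$ and the affine root groups $U_a$ as group schemes over $\bar k$. Put $\ms G_z=G_{z,0}/G_{z,0+}$, and similarly for $M$.

\begin{defi}\label{def:generic}
Let $n\geq1$ be an integer. An $M$-invariant $F$-linear form $X$ on $\operatorname{Lie}M$ is \emph{generic of depth $n$} if the following holds for a split maximal torus $T\subset M_{\bF}$. The form $\varpi^nX$ is integral on $X_*(T)\otimes O_{\bF}$, and the stabilizer of its reduction $\bar X\in X^*(T)\otimes\bar k$ in the Weyl group of $G$ is the Weyl group of $M$.
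\end{defi}

This is Yu's condition GE2. It implies $\bar X(\alpha^\vee)\neq0$ for roots $\alpha$ outside $M$. Extend $X$ by zero on these root spaces. For $z\in\cl B_M$, it defines a linear form $\chi_z$ on $G_{z,n}/G_{z,n+}\cong\operatorname{Lie}\ms G_z$. The $\ms G_z$-orbit of $\chi_z$ is closed, because $\chi_z$ is fixed by a maximal torus.

\begin{lem}\label{lem:stab}
The stabilizer of $\chi_z$ in $\ms G_z$ is $\ms M_z$. If $g\in G(\bF)$ carries $(z',\chi_{z'})$ to $(z,\chi_z)$, with $z,z'\in\cl B_M$, then $g\in G_{z,0+}M$.
\end{lem}
\begin{proof}
Choose $T\subset M$ whose apartment contains $z$ and $z'$. Write $g=hw$ with $h\in G_{z,0}$ and $w\in N_G(T)$. Let $h$ lie in the Bruhat cell of $v$ for a Borel subgroup of $\ms G_z$ containing the reduction of $T$. Restricting $hw\bar X=\bar X$ to the Cartan subalgebra, after removing the two Borel factors, gives $vw\bar X=\bar X$. Hence $vw\in M$. If $w=1$, this puts $h$ in the reductions of both $P$ and $\bar P$, which proves the first claim. In general $hv^{-1}$ fixes $\chi_z$, and $g=(hv^{-1})(vw)$.
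\end{proof}

\begin{lem}\label{lem:top}
Let $z\in\cl B_M$ and $z'\in\cl B$. Let $\eta$ be a linear form on $G_{z',n}/G_{z',n+}$ with closed orbit that agrees with $\chi_z$ on $G_{z,n}\cap G_{z',n}$. Then some $h\in G_{z,0+}$ satisfies $hz'\in\cl B_M$ and $h\eta=\chi_{hz'}$.
\end{lem}
\begin{proof}
Choose a torus $T\subset G$ whose apartment contains both points. Let $\nu$ be a cocharacter on which every root has the same sign as on $z'-z$. Its centralizers in $\ms G_z$ and $\ms G_{z'}$ are the same group $\ms L$. The form $\chi_z$ kills the positive $\nu$-weight spaces, $\eta$ kills the negative ones, and both have the same restriction $\eta_0$ to $\operatorname{Lie}\ms L$. Thus $\eta_0$ is the limit of $\chi_z$ under $\nu$ and of $\eta$ under $-\nu$.

A limit that stays in the orbit is conjugate to the original point under the corresponding unipotent radical \cite[Theorem 3.3]{BMRT}. So $\chi_z=u\eta_0$ and $\eta=u'\eta_0$, with $u\in G_{z,0}\cap G_{z',0+}$ and $u'\in G_{z,0+}\cap G_{z',0}$. After conjugating $T$ by $uu'$, both forms equal $\eta_0$. Then $\nu$ lands in $\ms M_z$, so $\ms L\cap\ms M_z$ contains a maximal torus. After conjugating by a lift of an element of $\ms L$, the reduction of $T$ lies in $\ms M_z$. Some $h\in G_{z,0+}$ then conjugates $T$ into $M$. The forms $h\eta$ and $\chi_{hz'}$ kill all root spaces and agree on the torus.
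\end{proof}

\subsection{Intertwining}
A \emph{polarized subgroup} at $z\in\cl B_M$ is a group
\[
 J=U'_{z,n/2}\,M_{z,n}\,\bar U'_{z,n/2+}
\]
for some parabolic $P'=MU'$. It is normalized by $M_{z,0}$ and has an Iwahori decomposition for every parabolic. The form $\chi_z$ extends to a homomorphism $\chi\colon J\to\bb G_a$ that kills the outer factors. For an affine root $a$ outside $M$,
\begin{equation}\label{eq:pol}
 \text{exactly one of $U_a$ and $U_{n-a}$ is contained in $J$.}
\end{equation}
We also extend $\chi$ from $M_{z,n}$ to $M_{z,n}U$, trivially on $U$.

For two such groups $H_1,H_2$, call $g\in G(\bF)$ \emph{irrelevant} if there is a morphism $t\mapsto j_t$ from $\bb A^1$ to $H_1\cap gH_2g^{-1}$ with $\chi(j_t)-\chi(g^{-1}j_tg)=t$. This depends only on $H_1gH_2$. We say that a sheaf is \emph{$H$-equivariant} if it transforms by $\chi^*\cl L_\psi$ under translation by $H$. By (V), a left $H_1$-equivariant and right $H_2$-equivariant sheaf vanishes at irrelevant points.

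\begin{prop}\label{prop:int}
Let $J_1,J_2$ be polarized subgroups at $z_1,z_2$.
\begin{enumerate}
\item Every $g\notin J_1MJ_2$ is irrelevant for $(J_1,J_2)$.
\item For any parabolic $P$, every $g\notin J_1P$ is irrelevant for $(J_1,M_{z_2,n}U)$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) Let $g$ be relevant. Testing on root groups and on the torus of a common apartment, we see that $\chi_{z_1}$ and $g\chi_{z_2}$ agree on $G_{z_1,n}\cap G_{gz_2,n}$. By Lemmas \ref{lem:top} and \ref{lem:stab}, $g=h_1mh_2$ with $m\in M$ and $h_i\in G_{z_i,s}$ for some $s>0$. If $s>n/2$ we are done. Otherwise we show that $s$ can be increased to the next jump within $J_1gJ_2$.

Absorb into $m$ the $M$-components of the leading terms of $h_1$ and $h_2$. Replacing $J_2$ by $mJ_2m^{-1}$, assume $m=1$. A root factor in $G_{z_1,s}\cap G_{z_2,s}$ can be moved between $h_1$ and $h_2$, and a factor of $h_i$ lying in $J_i$ can be discarded. So we may assume that each affine root $a$ occurring in a leading term occurs in only one of them, satisfies $a(z_1),a(z_2)\le s$, and has $U_a\not\subset J_1,J_2$.

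Suppose that such an $a$ exists. Then $U_{n-a}\subset J_i\cap G_{z_i,n-s}$ for both $i$. Let $v_t\in U_{n-a}$ have Teichm\"uller coordinate $t$, and put $j_t=h_1v_th_1^{-1}$. Then $j_t\in J_1$ and $g^{-1}j_tg=h_2^{-1}v_th_2\in J_2$. Since $\bar X(\alpha^\vee)\ne0$, the commutator formula shows that their values under $\chi$ differ by a nonzero multiple of $t$. This is a contradiction, so both leading terms vanish.

(2) Conjugate $J_2$ by a power of $\lambda(\varpi)$, for the $\lambda$ attached to this $P$, so that $g(J_2\cap\bar U)g^{-1}\subset G_{z_1,n+}$. Then $g\notin J_1MJ_2$, and (1) gives a line $j_t$. Removing the $\bar U$-factor of $g^{-1}j_tg$ gives the required line.
\end{proof}

\subsection{The sheaf attached to Yu's construction}\label{ss:yu}
Let $x\in\cl B_M$ be fixed by $\sigma$. Let $J$ be the polarized subgroup at $x$ defined by $P$, and put
\[
 J'=\sigma(J),\quad \bb G=G_{x,0},\quad \bb M=M_{x,0},\quad Q=\bb MJ,\quad d=\dim J'/(J\cap J').
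\]
The group $\overline{\bb M}=\bb M/\ker(\chi|_{M_{x,n}})$ contains $\bb G_a$ centrally. The map
\[
 J\bb MJ'\to\overline{\bb M},\qquad jmj'\mapsto\chi(j)\,m\,\chi(j')
\]
is well defined and equivariant for $\sigma$-conjugation by $Q$. For $\rho$ of type $X$, let $\cl F_\rho$ be the pullback of $\LL^{-d/2}\otimes\cl L_\rho$, extended by zero to $LG$. It is left $J$-equivariant, right $J'$-equivariant, and invariant under conjugation by $\lambda$. On $JJ'$ it equals $\cl F_0\otimes\rho$, with $\cl F_0$ of rank one.

Let $\bb H=U_{x,n/2}M_{x,n}\bar U_{x,n/2}$ and define
\[
 \kappa=R\Gamma_c\bigl(h\in J\backslash\bb H,\ \cl F_0(h\sigma(h)^{-1})\bigr).
\]
It carries an action of $M(F)_x\ltimes\bb H^\sigma$. This is the construction of \cite[Section 5]{TaY}, where $\kappa$ is identified with the twisted Heisenberg--Weil representation (cf.\ \cite{FKS}). Our proofs use only the next lemma.

\begin{lem}\label{lem:heis}
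The complex $\kappa$ is the Heisenberg representation of $\bb H^\sigma$ with central character $\psi\chi$, placed in degree $0$. A power of $\sigma$ fixing $P$ acts on it by a root of unity. With $R(\rho)=\kappa\otimes\rho$, the local system on $\bb G$ attached to $\Ind_{K_x^0}^{G(F)_{x,0}}R(\rho)$ is
\begin{equation}\label{eq:av}
 \gamma\longmapsto R\Gamma_c\bigl(h\in Q\backslash\bb G,\ \cl F_\rho(h\gamma\sigma(h)^{-1})\bigr).
\end{equation}
\end{lem}
\begin{proof}
Define $\kappa'$ using $\psi^{-1}$. By the Stone--von Neumann theorem, $\kappa=\kappa_0\otimes D$ and $\kappa'=\kappa_0^\vee\otimes D'$, where $\kappa_0$ is the Heisenberg representation. We compute $D\otimes D'=(\kappa\otimes\kappa')^{\bb H^\sigma}$ in the variables $w=hh'^{-1}\in J\backslash\bb H$ and $\gamma=h'\sigma(h')^{-1}\in JJ'$. The integral over $\gamma$ vanishes at irrelevant $w$, that is, for $w\notin J$. The point $w=1$ contributes $\LL^{-d}\otimes R\Gamma_c([JJ'/J])=\Lambda$. So $D$ and $D'$ are free of rank one, in opposite degrees. The support of $\cl F_0(h\sigma(h)^{-1})$ is a $d$-dimensional subgroup of the vector group $J\backslash\bb H$. By Artin vanishing both degrees are nonnegative, hence zero.

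Frobenius acts on $D$ and $D'$ by scalars with product $1$. Over $\cl O$, the trace formula expresses them as complex conjugate quadratic Gauss sums on a finite abelian $p$-group, up to a power of $\sqrt p$. So they are roots of unity.

Finally, the integral in \eqref{eq:av} over $Q\backslash\bb M\bb H=J\backslash\bb H$ is a $\sigma$-conjugation equivariant complex on $\bb M\bb H$ with stalk $\kappa\otimes\rho$ at $1$. By Lang's theorem it is $\cl L_{R(\rho)}$, and the remaining integration is induction.
\end{proof}

\section{Constant terms on loop groups}\label{s:ct}
In this section, we recover an equivariant sheaf on $LG$ from its constant term and apply this to orbital sheaves.

\subsection{Conventions}
A \emph{sheaf} on $LG$ is a compatible system of constructible complexes of finite Tor-dimension on bounded closed subschemes, each descending to the quotient by a congruence subgroup. We write pullbacks as formulas and $\int$ for $!$-pushforward along a variable. On a unipotent loop group $N$ with a chosen bounded open subgroup of volume $1$, put
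\[
 \int_N\cl A\,dn=R\Gamma_c(N/N',\cl A)\otimes\operatorname{vol}(N')
\]
for small $N'$. Here $\operatorname{vol}(N')$ is $\LL$ raised to the relative dimension.

Integration over a polarized subgroup $J_i$ against $\chi^*\cl L_\psi^{-1}$, with $\operatorname{vol}J_i=1$, defines functors $\cl A\mapsto e_i\cl A$ and $\cl A\mapsto\cl Ae_i$. They are left adjoint to the inclusions of left and right equivariant sheaves. The isomorphisms below come from base change and excision. They therefore hold with parameters, and equivariantly for subgroups of $LM\times LM$ that normalize the polarized subgroups.

Fix $J_1,J_2$, and let $\cl A$ be left $J_1$-equivariant and right $J_2$-equivariant. The Iwahori decompositions show that
\begin{equation}\label{eq:supp}
 mu\in J_1MJ_2\ \Longrightarrow\ mu\in(J_1\cap U)\,m\,(J_2\cap U)\qquad(m\in M,\ u\in U).
\end{equation}
For an intersection $N$ of unipotent radicals, normalize $\operatorname{vol}(J_2\cap N)=1$ and define $\delta_N$ by
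\[
 \operatorname{vol}\bigl(m^{-1}(J_1\cap N)m\bigr)=\LL^{2\delta_N(m)}.
\]
By \eqref{eq:pol}, $\delta_{\bar N}=-\delta_N$. Also $\delta_U(m)=\delta_U(1)+c(m)/2$, where the \emph{weight} $c(m)$ is the valuation of $\det(m|\operatorname{Lie}U)$.

\begin{defi}
The constant term of $\cl A$ is
\[
 \CT_P\cl A(m)=\LL^{-\delta_U(m)}\int_U\cl A(mu)\,du .
\]
Let $\alpha$ be a sheaf on $LM$, left $(J_1\cap M)$-equivariant and right $(J_2\cap M)$-equivariant. Let $\alpha^P$ be its pullback to $J_1P=(J_1\cap\bar U)MU$, extended by zero separately in each weight. Put $\Ind\alpha=(\LL^{\delta_U}\alpha)^Pe_2$.
\end{defi}

By Proposition \ref{prop:int} (1) and \eqref{eq:supp}, the integral is over a bounded set. For the same reason, $\CT_P$ commutes with restriction to bi-invariant closed subsets, and $\Ind\alpha$ is supported on $J_1\operatorname{supp}(\alpha)J_2$. So in proofs we may assume that supports are bounded. A change of variables shows that $\CT_P$ commutes with inversion and with translation by $LM$. For $(J_1,J_2)=(J,J')$, the integral of $\cl F_\rho$ runs over $(J\cap U)(J'\cap U)$, which has volume $\LL^{\delta_U(1)+d/2}$. Hence
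\begin{equation}\label{eq:CTF}
 \CT_P\cl F_\rho=\cl L_\rho .
\end{equation}

\subsection{Properties of the constant term}
\begin{prop}\label{prop:ct}
The following hold naturally in the sheaves involved.
\begin{enumerate}
\item $\CT_P\cong\CT_{P'}$ for any two parabolics. We write $\CT$.
\item $\cl A\cong\Ind\CT\cl A$.
\item Let $\Phi(g_1,g_2)$ have bounded support and be $(J_1,J_2)$-equivariant in each variable, for $\psi$ in $g_1$ and $\psi^{-1}$ in $g_2$. Then
\[
 \int_{J_1\backslash LG}\Phi(g,g)\cong\int_{(J_1\cap M)\backslash LM}(\CT\boxtimes\CT)\Phi(m,m).
\]
\item For a $(J_1,J_3)$-equivariant $\cl A$, let $\Delta\cl A(g_1,g_2)=\int_{J_2}\cl A(g_1jg_2)\otimes\cl L_\psi^{-1}(\chi(j))\,dj$. Define $\Delta_M$ in the same way on $LM$. Then $(\CT\boxtimes\CT)\Delta\cl A\cong\Delta_M\CT\cl A$.
\end{enumerate}
\end{prop}
\begin{proof}
Put $\cl A^U(g)=\int_U\cl A(gu)\,du$. By Proposition \ref{prop:int} (2), it is supported on $J_1P$. By equivariance, it equals $(\LL^{\delta_U}\CT_P\cl A)^P$ on the part of each weight.

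(1) Let $N=U'\cap\bar U$, and consider
\begin{equation}\label{eq:double}
 I(m)=\int_N\int_{U\cap U'}\int_{\bar N}\cl A(m\,v\,u\,\bar v)\,dv\,du\,d\bar v .
\end{equation}
Integrating first over $(u,\bar v)\in U$ gives $\cl A^U(mv)$. This is constant for $mvm^{-1}\in J_1$ and zero elsewhere. So $I=\LL^{2\delta_N+\delta_U}\CT_P\cl A=\LL^{\delta_{U'}}\CT_P\cl A$. Integrating first over $(v,u)\in U'$ similarly restricts $\bar v$ to $J_2$, and gives $I=\LL^{\delta_{U'}}\CT_{P'}\cl A$.

(2) We first check that $\CT\Ind\alpha\cong\alpha$, using $\bar P$. The sheaf $\alpha^P$ is already right $(J_2\cap P)$-equivariant, so $e_2$ is absorbed by the integral over $\bar U$. Since $m\bar U\cap J_1P=(J_1\cap\bar U)m$, we get
\[
 \CT_{\bar P}\Ind\alpha=\LL^{-\delta_{\bar U}+\delta_U+2\delta_{\bar U}}\alpha=\alpha .
\]

Restriction to $u\in J_2\cap U$ gives a map $\cl A^Ue_2\to\cl A$. It is an isomorphism, because every other $u$ is irrelevant for $(J_2,J_2)$. On $J_1P$, the weight of $g$ is the valuation of $g\omega$, where $\omega$ is a primitive generator of $\det\operatorname{Lie}U$ in a $J_1$-stable lattice of $\bigwedge\operatorname{Lie}G$. So the locus of weight $\ge c$ is closed in $J_1P$. Excision on $\cl A^U$ now gives a finite filtration of $\cl A$, whose graded pieces are $\Ind$ of the weight components of $\CT\cl A$. In particular, $\CT$ is conservative.

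The filtration gives triangles $\cl A_{<c}\to\cl A\to\cl A_{\ge c}$, in which the subscripts are the weights of the constant terms. The same construction for $\bar P$ gives triangles $\cl A'_{\ge c}\to\cl A\to\cl A'_{<c}$. The composite $\cl A'_{\ge c}\to\cl A_{\ge c}$ becomes an isomorphism under $\CT$, so it is one. Thus the filtration splits canonically, as in \cite[Section 3]{MV}.

(3) Apply (2) in the second variable. The operator $e_2$ can be moved to the first variable, where it acts trivially. What remains is an integral over $J_1\backslash J_1P=(J_1\cap P)\backslash LP$. The fiber over $m$ is $m^{-1}(J_1\cap U)m\backslash U$, and integration along it is $\LL^{-\delta_U}\CT$ in the first variable. This cancels the factor $\LL^{\delta_U}$ in $\Ind$.

(4) Use $P$ in $g_1$ and $\bar P$ in $g_2$. The two unipotent factors of $J_2$ are absorbed, and we obtain the integral of $\cl A(m_1u\,j\,m_2\bar u)$ over $U\times(J_2\cap M)\times\bar U$. Write $\delta^{ik}$ for $\delta_U$ formed with $(J_i,J_k)$. The normalizing exponent is $-\delta^{12}(m_1)+\delta^{23}(m_2)$. Moving $u$ past $jm_2$ adds $-2\delta^{23}(m_2)$, and the total is $-\delta^{13}(m_1m_2)$. The integral over $U\times\bar U$ is now \eqref{eq:double} for opposite parabolics, so it equals $\LL^{\delta^{13}}\CT\cl A(m_1jm_2)$.
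\end{proof}

\subsection{Orbital sheaves}
Let $b\in G(\bF)$ be basic, let $y\in\cl B$ be fixed by $b\sigma$, and let $\theta$ be a representation of $G_b(F)_{y,0}$. For a bounded closed subset $\Omega=G_{y,0}\Omega\bb G$ of $LG$, put
\[
 \cl W_\Omega(\gamma)=\int_{h\in G_{y,0}\backslash\Omega}\cl L_\theta(h\gamma\sigma(h)^{-1}b^{-1}).
\]
This is a proper pushforward of a local system. By Lang's theorem, the fiber over $\gamma$ is the finite set
\begin{equation}\label{eq:fiber}
 G_b(F)_{y,0}\backslash\{h\in\Omega\mid h\gamma=b\sigma(h)\}.
\end{equation}
Write $e$, $e'$ and $e_M$ for the averaging operators of $J$, $J'$ and $M_{x,n}$.

\begin{thm}\label{thm:orb}
Suppose that $b\in M(\bF)$, that $y\in\cl B_M$, and that $\theta$ is induced from $R(\rho_b)$. Let $\cl W^M_\Omega$ be the orbital sheaf on $LM$ attached to $\rho_b$ and $\Omega\cap LM$. Then
\[
 e\cl W_\Omega e'\cong\Ind(e_M\cl W^M_\Omega e_M),
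\]
compatibly with $\sigma$-conjugation by $\bb M$ and with restriction in $\Omega$.
\end{thm}
\begin{proof}
Let $J_y$, $Q_y$ and $\cl F_{\rho_b}$ be the objects of Section \ref{ss:yu} for $G_b$. The sheaf $\cl A(g)=\cl F_{\rho_b}(gb^{-1})$ is $(J_y,\sigma J_y)$-equivariant. By \eqref{eq:CTF}, $\CT\cl A(m)=\cl L_{\rho_b}(mb^{-1})$. Apply $\Delta$ twice to $\cl A$, with middle groups $J$ and $J'$. Let $\Phi(h_1,\gamma,h_2)$ be the value of the result at $(h_1,\gamma,\sigma(h_2)^{-1})$, restricted to $h_1,h_2\in\Omega$. By \eqref{eq:av},
\[
 (e\cl W_\Omega e')(\gamma)=\int_{h\in Q_y\backslash\Omega}\Phi(h,\gamma,h).
\]
By Proposition \ref{prop:ct} (1), $\CT$ commutes with $\sigma$. By (4), the constant term of $\Phi$ in all three variables is the analogous sheaf built from $\CT\cl A$. Apply (3) to $(h_1,h_2)$, equivariantly for $Q_y/J_y=M_{y,0}/M_{y,n}$. This gives $\CT(e\cl W_\Omega e')\cong e_M\cl W^M_\Omega e_M$, and (2) finishes the proof.
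\end{proof}

\section{Local shtukas and their reductions}\label{s:sht}
In this section, we express the cohomology of local shtuka spaces in terms of $\cl W_\Omega$ and $\cl F_\rho$.

We work over $\operatorname{Spd}\bb C_p$ with the formalism of \cite{Sch}. All spaces are partially proper, and all complexes are overconvergent and bounded below. So isomorphisms can be tested at geometric points $\operatorname{Spa}(C,O_C)$ in characteristic $p$, and we may assume $|C^\times|=\bb R_{>0}$. For an affine scheme $Y$ over $\bar k$, put $Y^\diamondsuit(R,R^+)=Y(R)$ and $Y^\dagger(R,R^+)=Y(R^\circ)$. Write $\bar R=R^\circ/R^{\circ\circ}$. A map of equivariant cohomology complexes is an isomorphism if the underlying non-equivariant map is one.

\subsection{A presentation by matrices}
Let $\cl G$ be the parahoric group scheme at $x$, and let $\xi$ generate the ideal of the untilt. Let $\cl S_V$ be the Satake sheaf on $\Gr_G=G(B_{\rm dR}^+)\backslash G(B_{\rm dR})$, and let $\Gr_V$ be its support. Define
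\[
 \cl Z(R,R^+)=\{g\in\cl G(W(R^\circ)[1/\xi])\mid [g]\in\Gr_V\}.
\]
A faithful representation of $\cl G$ embeds $\cl Z$ as a closed subspace of a product of closed discs, so $\cl Z$ is proper. Since $\xi$ is a unit in $W(R)$, there is a map $f\colon\cl Z\to\bb G^\diamondsuit$. Each $g$ also has a reduction $\bar g\in\ms Z(\bar R)$, for a fixed bounded closed $\bb G$-bi-invariant subscheme $\ms Z\subset LG$.

Let $\Sht$ be the stack of local $\cl G$-shtukas bounded by $\Gr_V$. Let $\cl M\to\Sht$ be the local shtuka space, which parametrizes quasi-isogenies to $b$. For a representation $\theta_1$ of $G(F)_{x,0}$ we have
\[
 i_b^*T_Vi_{1!}\cInd\theta_1=R\Gamma_c(\cl M,\cl L_{\theta_1}\otimes\cl S_V)
\]
by \cite[IX.3]{FS}. This fixes our sign convention for $V$, and we use the same one for $M$.

\begin{lem}\label{lem:pres}
\begin{enumerate}
\item The map $\cl Z\to\Gr_V$ is a torsor for left translation by $\bb G^\dagger$. The map $g\mapsto(\cl G,g\sigma)$ identifies $\Sht$ with the quotient $[\cl Z/\bb G^\dagger]$ by $\sigma$-conjugation. The local system attached to $\theta_1$ pulls back to $f^*\cl L_{\theta_1}$.
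\item The space $\cl M\times_{\Sht}\cl Z$ parametrizes pairs $(g,\bar h)$ with $\bar h\in LG(\bar R)$ and $\bar h\bar g=b\sigma(\bar h)$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The stack $\Sht$ is the quotient of a proper Schubert variety by $G(F)_{x,0}$, and this cover is the Lang torsor over $W(R)$ \cite[Lectures 22 and 23]{SW}. By properness, both torsor statements can be checked at geometric points \cite[Lemmas 12.5 and 12.11]{Sch}. There, shtukas are equivalent to Breuil--Kisin--Fargues modules \cite[Theorem 14.1.1]{SW}, and $\cl G$-torsors on the punctured spectrum of $W(O_C)$ are trivial \cite{An}. Both statements follow, the first by Beauville--Laszlo gluing.

(2) This is the usual reduction of quasi-isogenies (cf.\ \cite[Section 11.1]{FF}). A quasi-isogeny to any $b'$ is a solution of $hg=b'\sigma(h)$ on $\cl Y_{[r_0,\infty)}$. Let $\|h\|_r$ be its matrix norm at radius $r$, with $|\varpi|$ fixed. The equation bounds $\|h\|_{qr}/\|h\|_r$. So the convex function $\log\|h\|_r$ is at most $O(\log r)$, and hence is bounded above. The same holds for $h^{-1}$. Thus $h$ extends to $r=\infty$ and has a reduction $\bar h$.

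At a geometric point a quasi-isogeny to some $b'$ exists. So the $G$-bundle of $g$ has class $b$ exactly when $\bar g$ does. Over this open locus, both spaces in the statement are $G_b(F)$-torsors \cite[I.2.1, III.4.5]{FS}, and $h\mapsto\bar h$ is equivariant.
\end{proof}

\subsection{Sheaves on tubes}
There is a specialization map $\spe$ from the \'etale site of $\operatorname{Spa}(R,R^\circ)$ to that of $\operatorname{Spec}\bar R$. For a constructible complex $\cl W$ of finite Tor-dimension on $\operatorname{Spec}\bar R$, let $\cl W^\natural$ be the pushforward of $R\cl Hom(\spe^*\cl W,\Lambda)$ to $\operatorname{Spa}(R,R^+)$.

On a strictly totally disconnected space, the dual of $j_!\Lambda$ for a quasicompact open is the constant sheaf on its closure. By d\'evissage, $\cl W^\natural$ is overconvergent, commutes with pullback, and has stalk $(\cl W_{\bar z})^\vee$ at a rank-one point $z$. In particular, a sheaf $\cl W$ on $LG$ gives a sheaf $\cl W^\natural$ on $\cl Z$. If $\cl W$ is supported on a closed subscheme, then $\cl W^\natural$ is extended by zero from its open tube.

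\begin{defi}
For $\cl W$ on $LG$, equivariant for $\sigma$-conjugation by $\bb M$, put
\[
 \langle\cl W\rangle=R\Gamma\bigl([\cl Z/\bb M^\dagger],\ \cl W^\natural\otimes f^*\cl F_\rho\otimes\cl S_V\bigr).
\]
For $\alpha$ on $LM$, define $\langle\alpha\rangle_M$ in the same way, using $\cl Z^M=\cl Z\cap M$, $\cl L_\rho$ and the Satake sheaf $\cl S^M_V$ of $V|_{\widehat M}$.
\end{defi}

\begin{lem}\label{lem:av}
We have $\langle\cl W\rangle\cong\langle e\cl W\rangle\cong\langle\cl We'\rangle$, and likewise for $M$.
\end{lem}
\begin{proof}
It suffices to show that the non-equivariant cohomology vanishes if $e\cl W=0$. The group $J^\dagger$ is a product of closed discs. So pullback along the action $J^\dagger\times\cl Z\to\cl Z$ does not change cohomology. Now push forward along the projection to $\cl Z$. By the equivariance of $\cl F_\rho$, the stalk at $g$ has the tensor factor
\[
 R\Gamma\bigl(j\in J^\dagger,\ (\cl W(j\bar g)\otimes\cl L_\psi^{-1}(\chi(j)))^\natural\bigr).
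\]
Since $R\spe_*\Lambda=\Lambda$ for a polydisc, Poincar\'e duality on affine space identifies this with the dual of $(e\cl W)_{\bar g}=0$. The other cases are the same.
\end{proof}

For an integer $N>n$, put $\bb G_N=G_{x,N}$, $\cl Z_N=\bb G_N^\dagger\backslash\cl Z$ and $\ms Z_N=\bb G_N\backslash\ms Z$. The space $\cl Z_N$ is proper and finite-dimensional, and $\cl Z\to\cl Z_N$ has acyclic fibers. Our sheaves descend to $\cl Z_N$ for large $N$, and we take compactly supported cohomology there.

\begin{prop}\label{prop:pair}
For all $(b,y,\theta)$, we have
\[
 R\Hom_{G_b(F)_{y,0}}\bigl(\theta,\ i_b^*T_Vi_{1!}\cInd_{K_x^0}^{G(F)}R(\rho)\bigr)\cong\varinjlim_\Omega\,\langle\cl W_\Omega\rangle .
\]
The analogous formula holds for $M$, $\rho$ and $\langle-\rangle_M$.
\end{prop}
\begin{proof}
In Lemma \ref{lem:pres} (2), the conditions $\bar h\in\Omega$ define an exhaustion by open subspaces. Let $q_\Omega$ be the \'etale map from the quotient of such a subspace by $G_b(F)_{y,0}$ to $\cl Z$. The counit for the proper pushforward defining $\cl W_\Omega$ dualizes to a map $q_{\Omega!}\cl L_\theta^\vee\to\cl W_\Omega^\natural$. It is an isomorphism on stalks by \eqref{eq:fiber}. So the left side is the colimit of
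\[
 R\Gamma([\cl Z/\bb G^\dagger],\ \cl W_\Omega^\natural\otimes f^*\cl L\otimes\cl S_V),
\]
where $\cl L$ is the local system \eqref{eq:av}. For $M$, the corresponding formula is already the assertion.

By \cite[Section 27]{Sch}, $f^*\cl L$ is the integral of $\cl F_\rho(hf(g)\sigma(h)^{-1})$ over $h\in(Q\backslash\bb G)^\diamondsuit$. The closed subspace $Q^\dagger\backslash\bb G^\dagger$ contributes $\langle\cl W_\Omega\rangle$, because $Q^\dagger/\bb M^\dagger$ is acyclic. It remains to show that
\begin{equation}\label{eq:van}
 R\Gamma\bigl(\cl Z_C,\ \cl W_\Omega^\natural\otimes\cl F_\rho(hf\sigma(h)^{-1})\otimes\cl S_V\bigr)=0\qquad\text{for }h\notin Q(C)\bb G(O_C).
\end{equation}
We find a map $t\mapsto v_t$ from the closed unit disc to $\bb G^\dagger$ such that $\bar v_t=1$, $hv_th^{-1}\in J$ and $\chi(hv_th^{-1})=t$. Left translation by $v_t$ then fixes $\bar g$ and $[g]$ and twists the sheaf by $\cl L_\psi(t)$. So \eqref{eq:van} follows from (V). We may change $h$ within $Q(C)h\bb G(O_C)$.

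Suppose first that the image of $h$ in $\ms G_x(C)$ is not in $\ms M_x(C)\ms G_x(O_C)$. By Lemma \ref{lem:stab} and the closedness of the orbit, the form $\chi_x\circ\operatorname{Ad}h$ is not integral. So it takes the value $1$ on a topologically nilpotent vector $v$. Take $v_t\in G_{x,n}$ to be a lift of $tv$ in Teichm\"uller coordinates.

Otherwise, choose $h\in G_{x,s}(C)$ in its double coset with $s>0$ maximal. Then $s\le n/2$. By maximality, the leading term of $h$ has a coefficient $c$ with $|c|>1$ at an affine root $a$ with $U_a\not\subset Q$. By \eqref{eq:pol}, $U_{n-a}\subset J$. Take $v_t\in U_{n-a}$ with coordinate a suitable unit multiple of $t/c$.
\end{proof}

\section{Hyperbolic localization on tubes}\label{s:hyp}
In this section, we prove the following comparison of the pairings for $G$ and $M$.

\begin{thm}\label{thm:hyp}
Let $\alpha$ be a sheaf on $LM$ that is $M_{x,n}$-equivariant on both sides and equivariant for $\sigma$-conjugation by $\bb M$. Then $\langle\Ind\alpha\rangle\cong\langle\alpha\rangle_M$, naturally in $\alpha$.
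\end{thm}

\subsection{The flow near the attractor}
The scheme $\ms Z=\varprojlim\ms Z_N$ is affine, so we can fix $N>n$ with $\ms Z_N$ affine. Put $\mathbf G=\bb G/\bb G_N$, and let $\mathbf M$ and $\bar{\mathbf P}$ be the images of $\bb M$ and $\bb G\cap\bar P$. By Lemma \ref{lem:pres} (1), $g\mapsto(f(g),[g])$ is a closed immersion
\[
 \cl Z_N\hookrightarrow\cl X=\mathbf G^\diamondsuit\times\Gr_V .
\]
Let $s\in\bb G_m$ act on $\cl X$ and $\ms Z_N$ through conjugation by $\lambda([s])$. This commutes with $\sigma$-conjugation by $\bb M$, and $\cl F_\rho\boxtimes\cl S_V$ is constant along its orbits. The subspace $\cl Z_N$ is stable under $|s|=1$.

Let $\ms Z_N^+\subset\ms Z_N$ be the closed subscheme of points with a limit as $s\to0$. Let $\cl T\subset\cl Z_N$ be its open tube, and for $z\in\cl T$ let $\mu(z)=\lim_{s\to0}s\bar z$.

\begin{lem}\label{lem:flow}
For $z\in\cl Z_N(C)$ represented by $g$, the following are equivalent.
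\begin{enumerate}
\item $\bar g\in\bb G_NP$.
\item $z\in\cl T$.
\item $sz\in\cl Z_N$ whenever $|s|\le1$ is sufficiently close to $1$.
\end{enumerate}
In this case $\mu(z)$ is the class of the $M$-component of $\bar g$. Moreover, $\mu(sz)$ is a locally constant function of $|s|$ on the set where $sz\in\cl T$.
\end{lem}
\begin{proof}
Choose a section over $\bar k$ of the residue map of $O_C$, and a torus $T\subset M$ whose apartment contains $x$. By the Iwasawa decomposition, $\bar g=h_0wp$ with $h_0\in\bb G$, $w\in N_G(T)$ and $p\in P$. Use the section to view these elements over $O_C$.

Modulo $[\varepsilon]$, for a pseudo-uniformizer $\varepsilon$ with $|\varepsilon|$ close to $1$, the element $\xi$ is a unit multiple of $\varpi$. The matrix $g(wp)^{-1}$ then has finitely many polar coefficients, all topologically nilpotent. Taking $|\varepsilon|$ closer to $1$, we get $g(wp)^{-1}\in\cl G(W(O_C)/[\varepsilon])$. By smoothness, $g=hg'$ with $h\in\bb G(O_C)$ and $g'\equiv wp\bmod[\varepsilon]$.

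Put $\lambda'=w\lambda w^{-1}$. Then $sz=h_sg'_s$, where
\[
 h_s=\lambda([s])\,h\,\lambda'([s])^{-1},\qquad g'_s=\lambda'([s])\,g'\,\lambda([s])^{-1}.
\]
The matrix entries of $g'^{\pm1}$ that are multiplied by negative powers of $[s]$ are divisible by $[\varepsilon]$. So $g'_s\in\cl Z$ for $|s|\le1$ close to $1$. Hence (3) says that $h_s\in\mathbf G(O_C)$ for such $s$, and (2) says that $\bar h_s$ has a limit in $\mathbf G$. Both mean that the homogeneous generators of negative degree of $\bar k[\mathbf G]$ have absolute value $<1$ at $h$.

If the limit exists, it conjugates $\lambda'$ to $\lambda$. These cocharacters are then conjugate under the Weyl group of $\ms G_x$, so we may choose the decomposition with $w=1$. The existence of the limit now says that $\bar h\in\bb G_N(\bb G\cap P)$, which gives (1). Clearly (1) implies (2) and the description of $\mu(z)$.

Under (1), take $w=1$ and $\bar h\in\bb G_N$. The formulas show that $\mu(sz)=\mu(z)$ for $|s|\le1$ close to $1$. Local constancy follows, since the tube of a fiber of the limit map is open.
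\end{proof}

\begin{lem}\label{lem:annuli}
Let $\cl K$ be a complex on a locally closed subspace $\cl U\subset\cl X$. Suppose that for every geometric point $z$ of $\cl X$, the set $\{s\mid sz\in\cl U\}$ is a disjoint union of open and closed pieces $\{r_1<|s|\le r_2\}$ with $0\le r_1<r_2<\infty$. If $\cl K$ is constant on each piece, then $R\Gamma_c(\cl U,\cl K)=0$.
\end{lem}
\begin{proof}
The pieces have no compactly supported cohomology. So the pullback of $\cl K$ has zero $!$-pushforward along $\bb G_m^\diamondsuit\times\cl U\to\cl X$, $(s,z)\mapsto s^{-1}z$. Hence $R\Gamma_c(\bb G_m^\diamondsuit,\Lambda)\otimes R\Gamma_c(\cl U,\cl K)=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:hyp}}
Let $a=\dim(J\cap\bar U)/(\bb G_N\cap\bar U)$ and $\beta=\LL^{a+\delta_U}\alpha$. Let $\beta_N$ be the pullback of $\beta$ to $\bb G_NP$, extended by zero in each weight. Then $e\beta_N=(\LL^{\delta_U}\alpha)^P$, so $\langle\Ind\alpha\rangle=\langle\beta_N\rangle$ by Lemma \ref{lem:av}. By Lemma \ref{lem:flow}, this is the $\bb M^\dagger$-equivariant form of
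\[
 R\Gamma_c(\cl T,\cl K),\qquad\cl K=(\mu^*\beta)^\natural\otimes(\cl F_\rho\boxtimes\cl S_V).
\]
All subspaces and maps below are $\bb M^\dagger$-equivariant.

\emph{Step 1: restriction to the repelling part.} Let $\cl T^-\subset\cl T$ be the closed subspace of $z$ such that $sz\in\cl Z_N$ for all $|s|\ge1$. For any $z$, the set $B=\{|s|\mid sz\in\cl Z_N\}$ is closed in $\bb R_{>0}$. The radii with $sz\in\cl T$ form an open subset of $B$. By Lemma \ref{lem:flow}, they are the points of $B$ having a left neighborhood in $B$. So they form a topological disjoint union of intervals $(r_1,r_2]$ and at most one interval $(r_1,\infty)$. The last one corresponds to $\cl T^-$, and $\cl K$ is constant over each interval. Lemma \ref{lem:annuli} gives
\[
 R\Gamma_c(\cl T,\cl K)\cong R\Gamma_c(\cl T^-,\cl K).
\]

\emph{Step 2: extension to the whole repeller.} By Lemma \ref{lem:pres} (1) for $G$ and $M$, the intersection of $\cl Z_N$ with the fixed locus $\mathbf M^\diamondsuit\times\Gr_M$ is $\cl Z_N^M$. Let $q\colon\cl X^-\to\cl Z^M_N$ be the base change of the repeller
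\[
 \bar{\mathbf P}^\diamondsuit\times(\Gr_{\bar P}\times_{\Gr_G}\Gr_V)\longrightarrow\mathbf M^\diamondsuit\times\Gr_M .
\]
In each weight, $\cl X^-$ is locally closed in $\cl X$ \cite[VI.3]{FS}. A point $z\in\cl T^-$ has a limit in $\cl Z_N$ as $s\to\infty$, so it lies in $\cl X^-$. Since $\mu(sz)$ is constant for $|s|\geq1$ and tubes are open, $\mu(z)$ is the reduction of $q(z)$. Thus $\cl T^-\subset\cl X^-$ in each weight, and $\cl K$ extends to $\cl X^-$ as $q^*\beta^\natural\otimes(\cl F_\rho\boxtimes\cl S_V)$.

We claim that any quasicompact subset of $\cl X^-$ is carried into $\cl T$ by all $s$ with $|s|$ large. On an affinoid v-cover with pseudo-uniformizer $\varepsilon$, write $z=(f(m)u_1,[mu_2])$. Here $m\in\cl Z^M$, $u_1$ is a point of $\bar U$ over $W(R)/\varpi^N$, and $u_2\in\bar U(B_{\rm dR})$. The elements $\varpi$ and $\xi$ are coprime in $W(R^\circ)[1/[\varepsilon]]$. So, in root coordinates, a single $u$ over $W(R^\circ)[1/[\varepsilon]\xi]$ induces $u_1$ and approximates $u_2$ to any given order. For $|s|$ large, the conjugate $u_s$ of $u$ has coordinates in $[\varepsilon]W(R^\circ)[1/\xi]$. Then $sz$ is represented by $mu_s\in\cl Z$, whose reduction is $\bar m$. This proves the claim.

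By the claim and Lemma \ref{lem:flow}, a point $z\in\cl X^-$ lies in $\cl T^-$ exactly when $sz$ avoids the closed set $\cl Z_N\setminus\cl T$ for all $|s|\ge1$. Locally in $z$, only a compact range of $s$ has to be checked. So $\cl T^-$ is open in $\cl X^-$. Each orbit meets the complement in the empty set or in a region $\{0<|s|\le r\}$. Lemma \ref{lem:annuli} gives
\[
 R\Gamma_c(\cl T^-,\cl K)\cong R\Gamma_c(\cl X^-,\cl K)=R\Gamma\bigl(\cl Z_N^M,\ \beta^\natural\otimes q_!(\cl F_\rho\boxtimes\cl S_V)\bigr).
\]

\emph{Step 3: the twists.} The quotient $(J'\cap\bar U)/(\bb G_N\cap\bar U)$ has dimension $a+2\delta_U(1)$. By \eqref{eq:CTF} and Proposition \ref{prop:ct} (1), the pushforward of $\cl F_\rho$ along $\bar{\mathbf P}\to\mathbf M$ is therefore $\LL^{a+\delta_U(1)}\cl L_\rho$. By the geometric Satake equivalence \cite[VI.7.13, VI.11]{FS}, the pushforward of $\cl S_V$ along $\Gr_{\bar P}\to\Gr_M$ is $\LL^{c/2}\cl S_V^M$ in weight $c$. To fix the sign, note that for dominant $\nu$ the fiber over $\nu(\xi)$ meets the Schubert cell of $\nu$ in an affine space of dimension $c$. Finally,
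\[
 \beta^\natural=\LL^{-a-\delta_U(1)-c/2}\alpha^\natural .
\]
The twists cancel, and we obtain $\langle\alpha\rangle_M$. \qed

\section{Proofs of the main results}\label{s:main}
In this section, we combine the preceding results and pass to characteristic zero.

\subsection{Torsion coefficients}
Let $b\in M(\bF)$ be basic in $G$. After $\sigma$-conjugation in $M$, we may assume that $b$ is decent over a finite unramified extension $E/F$ that splits $M$.

\begin{thm}\label{thm:main}
There is an isomorphism as in Theorem \ref{thm:B}, natural in $V$, $\rho$, $\rho_b$ and $\Lambda$. On cohomology groups it has the following properties.
\begin{enumerate}
\item If $\rho$ and $\rho_b$ are representations of $M(F)_x$ and $M_b(F)_y$, it is equivariant for the resulting actions of these groups.
\item It is $W_E$-equivariant up to an unramified character of finite order that is independent of $V$, $\rho$, $\rho_b$ and $\Lambda$.
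\end{enumerate}
\end{thm}
\begin{proof}
By Lemma \ref{lem:av}, Theorem \ref{thm:orb} and Theorem \ref{thm:hyp},
\begin{equation}\label{eq:chain}
 \langle\cl W_\Omega\rangle\cong\langle e\cl W_\Omega e'\rangle\cong\langle\Ind(e_M\cl W_\Omega^Me_M)\rangle\cong\langle e_M\cl W^M_\Omega e_M\rangle_M\cong\langle\cl W^M_\Omega\rangle_M .
\end{equation}
Take the colimit over $\Omega$ and apply Proposition \ref{prop:pair}. The groups in (1) preserve $P$, $\lambda$ and the polarized subgroups, and they permute the sets $\Omega$. So (1) follows by transport of structure.

All spaces and maps in \eqref{eq:chain} are defined over $E$ or its residue field. The identification \eqref{eq:av}, for $G$ and for $G_b$, respects Frobenius up to the root of unity in Lemma \ref{lem:heis}. The usual Weil descent datum differs from this $E$-structure by a central element of $G_b(F)$, which is covered by (1). This proves (2).
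\end{proof}

We enlarge $E$ so that the character in (2) is trivial.

\subsection{Supercuspidal representations}\label{ss:char0}
\begin{proof}[Proof of Theorem \ref{thm:A} (1)]
After unramified twists, choose $\cl O$-lattices in $\rho$ and $\rho_b$. The twists do not change the restrictions to parahoric subgroups. The central actions on the complexes below are given by translation, so they can be restored at the end.

For trivial $V$ and $b=1$, the terms of \eqref{eq:chain} are finite sums over double cosets, and we may pass to $\cl O$ for each $\Omega$. This gives $\Hom_{K_x}(R(\rho),\pi)\cong\Hom_{M(F)_x}(\rho,\tau)$, which has dimension one. So $\pi$ is irreducible and supercuspidal by the usual intertwining criterion.

Now let $V$ and $b$ be arbitrary. Both sides of Theorem \ref{thm:B} are direct sums over the Kottwitz invariant of $\bar h$ in $\pi_1(G)$, and \eqref{eq:chain} respects this grading. Let $\Gamma\subset Z_G(F)$ be a torsion-free cocompact lattice. It permutes the summands freely. The representations $\cInd_{K_x^0\Gamma}^{G(F)}R(\rho)$ and $\cInd_{M(F)_{x,0}\Gamma}^{M(F)}\rho$ are admissible, since rationally they are finite sums of twists of $\pi$ and $\tau$. Hecke operators preserve admissible complexes \cite[VII.7.9, IX.2.2]{FS}. So over $\cl O$, each summand has finitely generated cohomology groups. These are the limits of the corresponding groups over $\Lambda$.

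Theorem \ref{thm:main} therefore holds on cohomology over $\cl O$ and $\overline{\bb Q}_\ell$. Take coinvariants under $K_x/K_x^0=M(F)_x/M(F)_{x,0}$. There is no higher homology, because $\Gamma$ acts freely. Then take invariants under $K_y/K_y^0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A} (2)]
Write $b=b_0$, and let $\pi'$ be an irreducible subquotient. Suppose that $\pi'$ contains the character $\psi\eta$ of $G_b(F)_{y,s}$, where $s\ge n$ and $\eta$ is a rational linear form on $G_{y,s}/G_{y,s+}$. Let $\theta$ be induced from $\psi\eta$. By the finiteness above, the left side of Proposition \ref{prop:pair} is nonzero for some $\Lambda$. By Lemma \ref{lem:av}, $e\cl W_\Omega\ne0$ for some $\Omega$. The integrand of $\cl W_\Omega$ at $h\in G_{y,s}\backslash\Omega$ transforms by $h^{-1}\eta$ under left translation by $G_{h^{-1}y,s}$. By (V), there is an $h$ such that
\begin{equation}\label{eq:agree}
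 h^{-1}\eta=\chi_x\quad\text{on}\quad G_{h^{-1}y,s}\cap G_{x,n}.
\end{equation}
If $s>n$, then $h^{-1}\eta$ kills all weight spaces that are nonnegative on $x-h^{-1}y$, so it is unstable. By the existence of unrefined minimal $K$-types \cite{MP}, $\pi'$ has depth at most $n$.

Among the points $y$ such that $\pi'$ has $G_b(F)_{y,n+}$-fixed vectors, choose one with $\dim\ms G_y$ minimal. Choose $\eta$ as above with $s=n$. If the orbit of $\eta$ were not closed, Kempf's theorem \cite{Ke} would give a proper rational parabolic subgroup of $\ms G_y$ whose nilradical is killed by $\eta$. The corresponding facet would contradict minimality. So the orbit is closed.

Apply Lemma \ref{lem:top} to \eqref{eq:agree}. After $\sigma$-conjugating $b$, we may assume that $y\in\cl B_M$ and $\eta=\chi_y$. Since $b\sigma$ fixes $(y,\eta)$, Lemma \ref{lem:stab} gives $b\in G_{y,0+}M$. By Lang's theorem for $G_{y,0+}$, we may assume that $b\in M(\bF)$.

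For $n/2<s\le n$, let $J_s$ be the group of rational points of $U_{y,s}M_{y,n}\bar U_{y,s}$. We know that $\pi'$ contains $(J_n,\psi\chi)$. Suppose that it contains $(J_{s+},\psi\chi)$ with $s<n$. Then it contains some character of $J_s$ extending this one. By genericity, $G_b(F)_{y,n-s}$ permutes these extensions transitively. So $\pi'$ contains $(J_s,\psi\chi)$, and by induction it contains $(J_{n/2+},\psi\chi)$. By the Stone--von Neumann theorem, this isotypic part is $\kappa\otimes\rho_b$ for some nonzero $\rho_b$ of type $X$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:C}]
The representation $\pi$ is obtained by alternately twisting by $\phi_j$ and applying $\cInd R(-)$ along $G^j\subset G^{j+1}$. The same holds for $\pi_b$. Each induction step preserves the multiplicity spaces by \eqref{eq:sc}.

For the twists, decompose $V$ by characters $\nu$ of the torus dual to $D=G^j/G^j_{\rm der}$. The Hecke stack of $G^j$ maps to that of $D$. By the case of tori \cite[IX.6]{FS}, twisting both representations by $\phi_j$ twists the $\nu$-part of the multiplicity space by a character of $W_E$ that depends only on $(D,\phi_j,\nu)$. The same character arises for $G^0$ through $G^0\to D$. Hence all the twists can be moved to $G^0$.
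\end{proof}

\end{document}
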